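\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{Thm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CQ}{{\mathcal Q}}
\newcommand{\CV}{{\mathcal V}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\fU}{{\mathfrak U}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ram}{\mathrm{Ram}}

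\title[The Severi problem with prescribed singularities]{On the Severi problem for curves with prescribed singularities in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that integral plane curves of given degree, with singularities of prescribed types and any given number of additional nodes, form an irreducible variety as soon as the degree exceeds a linear function of the weight of the prescribed singularities. The ground field has arbitrary characteristic, and the linear order of the bound is optimal. We also obtain the irreducibility of Severi varieties on arbitrary blow-ups of the plane for a cone of classes, and a version of Zariski's theorem for subvarieties of positive codimension in Severi varieties.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be an algebraically closed field, and let $V^\irr_{g,d}\subseteq|\CO_{\PP^2}(d)|$ be the Severi variety of integral curves of degree $d$ and geometric genus $g$. In characteristic zero, its general member is nodal by a theorem of Zariski \cite{Zar82}, and it is irreducible by a theorem of Harris \cite{Har86}. Christ, He and Tyomkin proved both statements in every characteristic \cite{CHT23}, and later extended them to many toric surfaces \cite{CHT25}. The goal of this paper is to extend their irreducibility theorem to curves that have, besides nodes, arbitrary prescribed singularities.

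Some restriction is needed, since Zariski found two families of sextics with six cusps. In characteristic zero, Ran proved irreducibility for one ordinary multiple point and any number of nodes \cite{Ran89}. Kang did so for at most three cusps, with two possible exceptions in degrees five and six \cite{Kan89a}, and for $\kappa$ cusps when $\kappa\le\frac{d+1}{2}-g$ \cite{Kan89b}. The criteria of Greuel, Lossen and Shustin \cite{GLS00} allow arbitrary singularities but restrict the number of nodes. For $\delta$ nodes and $\kappa$ cusps they require $\frac{25}{2}\delta+18\kappa<d^2$.

Positive characteristic adds a new difficulty. Tangent space computations no longer control the singularities of the general member of a family, and cusps may appear without imposing any condition; see Tyomkin \cite{Tyo13} and Example~\ref{ex:strange}. Such curves can occur as components of degenerations of well-behaved ones.

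\subsection{The main result}
Let $C$ be a reduced plane curve. Consider the minimal sequence of blow-ups over its non-nodal singular points after which the strict transform meets the exceptional divisor transversally at smooth points. The {\em type} $\bD$ of $C$ is the corresponding Enriques diagram. It records the proximity relations among the centers and the multiplicities $m_i$ of the curve at them. Set
$$M(\bD):=\sum m_i\qquad\text{and}\qquad\delta(\bD):=\sum\binom{m_i}{2},$$
and call $M(\bD)$ the {\em weight} of $\bD$. A cusp has weight $4$, an ordinary $n$-fold point with $n\ge3$ has weight $n$, and nodes are not counted. Let $V_{g,d}(\bD)\subseteq V^\irr_{g,d}$ be the locus of curves of type $\bD$.

\begin{Thm}
Let $\bD$ be any type, and let $d\ge 260\,M(\bD)$ be a positive integer. Then, in any characteristic, $V_{g,d}(\bD)$ is non-empty and irreducible for every $0\le g\le\binom{d-1}{2}-\delta(\bD)$.
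\end{Thm}

For the empty type this is the Main Theorem of \cite{CHT23}, which we use in the proof. The linear order of the bound cannot be improved, even for cusps: for infinitely many $d$ we exhibit reducible families of curves with nodes and $3d-12$ cusps (Proposition~\ref{prop:sharp}). The constant $260$ is surely not optimal, and we do not know the best one.

One may also fix the positions of the singular points arbitrarily.

\begin{thm}\label{thm:blowup}
Let $\pi\colon S\to\PP^2$ be a birational morphism from a smooth projective surface, and $\CL$ a line bundle of non-negative degree on every $\pi$-exceptional curve. Set $d:=\CL.\pi^*\CO(1)$ and $M:=3d+\CL.K_S$. If $d\ge\max\{1,260M\}$, then for every $0\le g\le p_a(\CL)$ the variety $V^\irr_{g,\CL}$ of integral curves of geometric genus $g$ in $|\CL|$ is irreducible of dimension $-\CL.K_S+g-1$, and its general member is nodal.
\end{thm}

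Both results depend on the following extension of Zariski's theorem. For an integral plane curve with normalization $f\colon X\to\PP^2$, let $r$ be the degree of the divisor of zeros of $df$. It is at least the number of singular branches.

\begin{thm}\label{thm:zariski}
Let $Z\subseteq V^\irr_{g,d}$ be an irreducible subvariety of codimension $k$. If $d\ge42(k+1)$, then $r\le2k$ for a general member of $Z$.
\end{thm}

In positive characteristic, a linear lower bound on $d$ is necessary here as well (Example~\ref{ex:strange}).

\subsection{The techniques and the idea of the proof}
We keep the plan of Severi and Harris: degenerate to rational curves, and then permute their nodes. The obstacle is that the prescribed singularities may gather on a component of small degree and large genus, where they impose fewer conditions than expected. Most of our work goes into avoiding such limits.

We show that {\em any} subvariety of small codimension in a Severi variety has a boundary divisor along which one component carries almost all of the degree and of the genus (Theorem~\ref{thm:large}). To find it, we attach to each boundary divisor its metric dual graph, and choose a divisor whose graph is extremal. The positivity of cotangent lines then forces the other components to be rigid (Lemma~\ref{lem:rigid}). This combines the idea of Mori's bend and break \cite{Mor79} with that of the negativity lemma. The initial degeneration comes from a bound on the codimension of the locus of reducible curves (Lemma~\ref{lem:purity}). Its proof uses rational functions with few zeros, in the spirit of Diaz \cite{Dia84} and Looijenga \cite{Loo95}. Neither argument uses generic smoothness.

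Theorem~\ref{thm:zariski} follows by induction. It guarantees that the large component has unobstructed deformations. We can therefore freeze the remaining components, and create a single node by Schiffer variations on the large one.

\subsection{The structure of the paper}
Section~\ref{sec:prelim} contains preliminaries, and Section~\ref{sec:lemmata} the two general lemmata just mentioned. We construct the degenerations in Section~\ref{sec:large}, and prove Theorem~\ref{thm:zariski} in Section~\ref{sec:zariski}. In Section~\ref{sec:jets} we lower the genus of maps with prescribed jets. The Main Theorem and Theorem~\ref{thm:blowup} are proved in Section~\ref{sec:main}, and Section~\ref{sec:examples} contains the examples.

\section{Families of plane curves}\label{sec:prelim}

In this section we fix the terminology and collect some elementary estimates. We may assume that $K$ is uncountable. The genus of an integral plane curve always means its geometric genus.

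\subsection{Families and their limits}
By \cite[Proposition~2.7 and the Main Theorem]{CHT23}, $V^\irr_{g,d}$ is irreducible of dimension $3d+g-1$ for $0\le g\le\binom{d-1}2$. Its general member is nodal by Zariski's theorem as proved there. For a plane curve $C=\sum n_jC_j$, whose distinct components $C_j$ have degrees $d_j$ and genera $g_j$, set
$$G(C):=\sum g_j\qquad\text{and}\qquad E(C):=\sum(3d_j+g_j-1).$$
Thus an irreducible variety of plane curves with general member $C$ has dimension at most $E(C)$. We call $C_j$ {\em simple} if $n_j=1$.

\begin{defn}
A {\em family} of degree $d$ and genus $g$ is an irreducible closed subset $Z\subseteq|\CO_{\PP^2}(d)|$ whose general member is integral of genus $g$. Its {\em defect} is $k:=3d+g-1-\dim Z\ge 0$, and $r(Z)$ denotes the value of $r$ for its general member. A {\em limit} of $Z$ is a stable map in the closure of the locus of normalizations of general members of $Z$.
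\end{defn}

By \cite{AO01} and \cite[Theorem~2.7]{EHKV}, this closure admits a finite cover by a normal proper variety $\CZ$ carrying a family of stable maps. The same holds if we mark some points. Every member of $Z$ is the image cycle of a limit. The nodes of a limit lie over singular points of its image cycle.

By a {\em component} of a stable map we mean the normalization of an irreducible component, together with its special points. It is {\em simple} if its image is a simple component of the image cycle, and {\em large} if its image has degree greater than $d/2$. Large components are simple, and both properties are preserved under generization. A {\em self-node} of a component is a node with both branches on it. A {\em leaf} is a component that maps isomorphically onto a line and has exactly one special point.

\begin{lem}\label{lem:E}
Let $C$ be the image cycle of an unmarked stable map of degree $d$ and genus $g$, and let $v$ be the number of special points on its non-contracted components. Then $G(C)\le g$ and $E(C)\le3d+g-1-v/2$. In particular, $E$ does not increase under specialization of plane curves.
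\end{lem}

\begin{proof}
Let $d_Y$ and $g_Y$ be the degrees and the genera of the non-contracted components. Then $G(C)\le\sum g_Y\le g$ and $E(C)\le\sum(3d_Y+g_Y-1)$. Stability gives $2g-2\ge\sum(2g_Y-2)+v$.
\end{proof}

\begin{lem}\label{lem:r}
If a simple component of a limit of $Z$ has invariants $d_1,g_1,r_1$, then $r(Z)\le r_1+2(d-d_1)+2(g-g_1)$.
\end{lem}

\begin{proof}
The pullback of $\CO(1)$ under the Gauss map has degree $2d+2g-2-r$. The Gauss map of the given component is part of a limit of Gauss maps.
\end{proof}

Let $Y$ be a simple component of a stable map of genus $g$. The connected components of the union of the other irreducible components will be called {\em pieces}.

\begin{lem}\label{lem:pieces}
Let $g_1$ be the genus of $Y$, $C$ its image, and $C+R$ the image cycle. Suppose that every contracted piece attached at a single point has positive arithmetic genus. Let $u$ be the number of non-contracted pieces, and $\sigma$ the number of self-nodes of $Y$. Then at most $g-g_1-G(R)+u-\sigma$ branches of nodes on $Y$ lie over smooth points of $C$.
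\end{lem}

\begin{proof}
If a piece $P$ has arithmetic genus $h_P$ and is attached at $v_P$ points, then $g-g_1=\sigma+\sum(h_P+v_P-1)$. The genera of the non-contracted pieces add up to at least $G(R)$. Self-nodes, and contracted pieces with $v_P\ge2$, lie over singular points of $C$.
\end{proof}

\subsection{Maps with prescribed jets}
A {\em jet} of length $m$ is a morphism $\gamma\colon H\to\PP^2$, where $H=\coprod\Spec K[z]/(z^{n_\alpha})$ and $\sum n_\alpha=m$.

\begin{defn}
Let $\CQ_{g,d}(\gamma)$ be the stack of tuples $(X,\iota,L,s)$, where $X$ is a connected nodal curve of arithmetic genus $g$, $\iota$ embeds $H$ in its smooth locus, $L$ is a line bundle of degree $d$, and $s\in H^0(X,L)^3$ is such that $\iota^*s$ lies in $\iota^*L\otimes\gamma^*\CO(-1)$. Let $\CV_{g,d}(\gamma)$ be the open substack where $X$ is smooth, $s$ has no base points, and the induced map $f\colon X\to\PP^2$ is birational onto its image.
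\end{defn}

We identify $H$ with the divisor $\iota(H)$. Given a point $x$ of $\CQ_{g,d}(\gamma)$ and an effective divisor $B$ of degree $b$ in the smooth locus of $X$, multiplying $s$ by the equation of $B$ gives a point $x+B$ of $\CQ_{g,d+b}(\gamma)$. Contracting a leaf in a one-parameter family turns it into a base point.

\begin{lem}\label{lem:smooth}
Every irreducible component of $\CQ_{g,d}(\gamma)$ has dimension at least $3d+g-1-m$. Suppose that $X$ is irreducible, $s$ has no base points, $f$ is birational onto its image and immersive at the nodes, and $3d>m+r$. Then $\CQ_{g,d}(\gamma)$ is smooth of this dimension at $(X,\iota,L,s)$, and the nodes can be smoothed independently. If $\gamma$ varies, the total space is smooth over the space of jets at this point.
\end{lem}

\begin{proof}
The triples $(X,\iota,L)$ form a smooth stack of dimension $4g-4+m$. The section $s$ belongs to a vector bundle lying between $L(-H)^3$ and $L^3$, of Euler characteristic $3(d+1-g)-2m$. This gives the lower bound.

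For the other assertions, it suffices to show that $H^1(L(-H))^3$ is spanned by the obstructions to extending $s$ along the deformations obtained by regluing $X$ and $L$ at smooth points. A functional vanishing on them is a triple $\omega\in H^0(\omega_X\otimes L^{-1}(H))^3$ with $\omega\cdot s=\omega\cdot ds=0$. It has no residues at the nodes, since $f$ is immersive there. Hence $\omega=\varphi\,(s\times ds)$, where $\varphi$ is a section of $L^{-3}(H+\Ram)$ on the normalization, and $\Ram$ is the divisor of zeros of $df$. This bundle has negative degree.
\end{proof}

\section{Purity and rigidity}\label{sec:lemmata}

This section contains the two main tools. The first gives a lower bound for the dimension of a locus of degenerate curves. The second gives an upper bound for the moduli of their components.

\subsection{The locus of reducible curves}

\begin{lem}\label{lem:purity}
Let $Z$ be a family of genus $g$, and $Z'$ an irreducible component of the locus of its non-integral members. If a general member $C$ of $Z'$ has a simple component, then $\dim Z-\dim Z'\le g-G(C)+1$.
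\end{lem}

\begin{proof}
Slice $Z$ by hyperplanes through a general point $z\in Z'$ and shrink it. This can only decrease $g$, so we may assume that $Z'=\{z\}$. Set $n:=\dim Z$, and write $C_z=\sum n_jC_j$ with $n_1=1$. Fix a discrete valuation of the function field of $Z$ centered at $z$, and let $X_0$ be the corresponding limit.

For $N\gg0$, pick very general points $p_1,\dots,p_N\in C_1$, and $q_{j,1},\dots,q_{j,N+1}\in C_j$ for each $j$. Intersect the family with general lines through these points. After passing to a finite cover of $Z$ and shrinking it, the points extend to disjoint sections. We can choose these so that, for each $j$, all the $q_{j,l}$ meet the same component of $X_0$. Set
$$P:=\sum_lp_l\qquad\text{and}\qquad Q:=\sum_{j\ge2}\ \sum_{l\le g_j+1}q_{j,l}.$$
We may assume that the normalization $X$ of the generic curve is smooth. Evaluation at all the $q_{j,l}$ embeds $\PP H^0(X,P-Q)$ in a projective space $\PP$. Let $T_0\subseteq Z\times\PP$ be the closure. Then $\dim T_0\ge n+N-\deg Q-g$.

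\subsubsection*{Step 1: The points of $T_0$}
A point $\tau\in T_0$ over $y\in Z$ is the limit of a function $\varphi$ along a discrete valuation. Take a semistable model of the map on which all the sections are marked. Let $Y$ be its component over $C_y$ if $y\ne z$, and over $C_1$ if $y=z$. Scale $\varphi$ to be a unit at the generic point of $Y$.

Then $\varphi$ has no vertical poles. Otherwise, clearing them would give a non-zero section on the connected special fiber that vanishes on $Y$ and is constant on every piece. So $\varphi$ reduces to a non-zero section $\varphi_\tau\in H^0(Y,P)$, and to a constant on every piece. The coordinates $q_{1,l}$ of $\tau$ determine $\varphi_\tau$ up to a scalar. For $j\ge2$, the coordinate $q_{j,l}$ is the value of $\varphi_\tau$ at some point of $Y$. This point lies over $q_{j,l}(y)$ if $y\ne z$, and over a singular point of $C_z$ if $y=z$. In particular, $\tau\mapsto[\varphi_\tau]$ is finite-to-one over $z$.

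Along the fixed valuation, a function in $H^0(X,P-Q)$ reduces to zero on the components containing the $q_{j,l}$ with $j\ge2$. Hence there is a point $\tau_0\in T_0$ over $z$ at which all these coordinates vanish. Define $T_i$ inductively as an irreducible component through $\tau_0$ of the zero locus in $T_{i-1}$ of the coordinate $q_{2,g_2+1+i}$. A non-zero section of $\CO(P)$ has only $N$ zeros, so some $T_i$ lies over $z$. Take the first such $i\ge1$, and let $\tau\in T_i$ be general.

\subsubsection*{Step 2: Counting zeros}
Specialize the generic point of $T_{i-1}$ to $\tau$, and let $\varphi$ be the section attached to that generic point. Let $U_j\subseteq C_j$ be the set of smooth points of $(C_z)_{\rm red}$ on $C_j$. Denote by $z_j$ the number of zeros of $\varphi$ that specialize to $U_j$. Then $\sum z_j\le N$.

The section $\varphi_\tau$ lies in $H^0(Y,P-A)$ for one of finitely many divisors $A$ of degree $N-z_1$ supported outside $U_1$. The line bundle $\CO(P-A)$ is general of degree $z_1$. Therefore $z_1\ge g_1+\dim T_i$.

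Let $j\ge2$. On a semistable model with the zeros of $\varphi$ marked, rescale and reduce $\varphi$ on each component dominating $C_j$, and let $\varphi_j$ be the product of the norms of these reductions. The orders of the reductions at the two branches of a node are opposite, and on each contracted component they have total degree zero. Hence the divisor of $\varphi_j$ on $U_j$ is the specialization of the zeros of $\varphi$. So $\varphi_j\in H^0(A)$ for a divisor $A$ of degree $z_j$ on the normalization of $C_j$, supported outside $U_j$. Moreover, $\varphi_j$ vanishes at $t_j$ very general points, where $t_2=g_2+i$ and $t_j=g_j+1$ for $j>2$. Thus $h^0(A)>t_j>g_j$. It follows that $A$ is non-special, and $z_j\ge t_j+g_j$. Summing up,
$$N\ge\dim T_i+G(C_z)+\deg Q+i-1\ge n+N-g+G(C_z)-1.\qedhere$$
\end{proof}

\subsection{Extremal boundary divisors}
We use the fact that the cotangent line at a marked point has positive degree on every complete non-constant one-parameter family of stable pointed curves with smooth general member; see \cite[Theorem~0.4]{Kee99}.

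\begin{lem}\label{lem:psi}
Consider a complete non-constant one-parameter family of pointed stable maps to $\PP^2$ with smooth general source. If a marked point $\sigma$ has constant image, then its cotangent line has positive degree.
\end{lem}

\begin{proof}
If the images sweep out the plane, then $\sigma^2<0$ by the Hodge index theorem. If the maps are constant, we apply the fact above. Otherwise they have a fixed image curve. After a base change, mark the preimages of three general points of this curve. These stay away from $\sigma$, and the pointed source determines the map up to finitely many choices. So we get a non-constant family of stable pointed curves. Finally, stabilization can only lower the degree of the cotangent line.
\end{proof}

Let $\CZ$ be as in Section~\ref{sec:prelim}, possibly with marked points. A {\em rooted divisor} is a prime divisor $B\subset\CZ$ together with a component $Y$ of its geometric generic curve, called the {\em root}. Let $\CR$ be a non-empty set of rooted divisors of one of the following two kinds.
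\begin{enumerate}
\item[(a)] All the divisors are components of a given effective Cartier divisor $\Lambda$.
\item[(b)] Each divisor comes with a node, which is a self-node of the root or joins the root to a leaf. In this case $\Lambda$ denotes the locally defined Cartier divisor on which this node persists.
\end{enumerate}

\begin{defn}
A complete curve $\Phi$ through a general point of $B$ is {\em admissible} if the following hold.
\begin{enumerate}
\item The root is constant along $\Phi$ as a pointed map, and so is the leaf if there is one.
\item The degree of $\Lambda$ on $\Phi$ is non-negative.
\item At every point of $\Phi$, every \'etale local component of $\Lambda$, rooted at the generization of $Y$, belongs to $\CR$.
\end{enumerate}
\end{defn}

Here we freely replace $\Phi$ by a finite cover on which the components and the nodes are labeled. In case (b), condition (1) implies that $\Lambda$ has degree zero.

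\begin{lem}\label{lem:rigid}
Some member of $\CR$ contains no admissible curve.
\end{lem}

\begin{proof}
Define the {\em size} of a component of degree $e$ and genus $h$ with $v$ special points to be $3e+3h-2+v$. By stability, the size increases strictly under any generization that smooths a node on the component. Let $\lambda$ be a local equation of $\Lambda$. Define the {\em length} of a node over $B$ to be $\ord_B(t)/\ord_B(\lambda)$, where $t$ is its smoothing parameter.

An {\em exploration} is an ordering $Y_1=Y,Y_2,\dots$ of the components, together with nodes $e_i$ joining each $Y_i$, $i\ge2$, to an earlier component. The set $\CR$ is finite. Choose a member and an exploration for which the sequence
$$\big({\rm size}(Y_1),\,-{\rm length}(e_2),\,{\rm size}(Y_2),\,-{\rm length}(e_3),\dots\big)$$
is lexicographically maximal, and suppose that $\Phi$ is admissible. We prove the following by induction on $i$: the components $Y_1,\dots,Y_i$ are constant along $\Phi$, and on every local component $B'$ of $\Lambda$ at a point of $\Phi$, all their nodes persist and $e_2,\dots,e_i$ have the same lengths as on $B$.

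For $i=1$, this follows from admissibility and the maximality of ${\rm size}(Y_1)$. Assume it for $i-1$, and let $\beta/\alpha$ be the length of $e_i$ on $B$. The node $e_i$ persists on each $B'$, where its length is at least $\beta/\alpha$ by maximality. Since $\CZ$ is normal, $t_{e_i}^\alpha/\lambda^\beta$ is regular at every point of $\Phi$. It is a unit at a general point of $B$. So it restricts to a non-zero section of a line bundle on $\Phi$ of degree
$$-\alpha\psi-\beta\deg(\Lambda|_\Phi),$$
where $\psi$ is the degree of the cotangent line of $Y_i$ at $e_i$. The image of $e_i$ is constant, so Lemma~\ref{lem:psi} shows that $Y_i$ is constant and that the section vanishes nowhere. Hence $e_i$ has length $\beta/\alpha$ on each $B'$. By the maximality of ${\rm size}(Y_i)$, all the nodes of $Y_i$ persist on $B'$. This completes the induction.

Thus the stable map is constant along $\Phi$. This is impossible, since $\CZ$ is finite over the space of stable maps.
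\end{proof}

\section{Degenerations with a large component}\label{sec:large}

The goal of this section is the following theorem.

\begin{thm}\label{thm:large}
Let $Z$ be a family of genus $g$, defect $k$ and degree $d\ge40(k+1)$, and let $\Sigma\subset\PP^2$ be finite. Then there is an irreducible variety of limits of $Z$ whose general member has a large component $Y$, and either
\begin{enumerate}
\item[(i)] $Y$ has a self-node that does not lie over $\Sigma$, or
\item[(ii)] $Y$ meets a leaf whose image misses $\Sigma$.
\end{enumerate}
The images of $Y$ form a family $Z_1$ of degree $d-a$, genus $g_1\ge g-3k-4$ and defect $k_1$, where $k_1\le k-2a$ in case {\rm(i)}, and $k_1\le k-2(a-1)$ in case {\rm(ii)}. If $k_1=k$ in case {\rm(ii)}, then $g_1=g$, and a general member of $Z_1$ with an arbitrary leaf attached is a limit of $Z$. If some limit of $Z$ satisfies {\rm(i)}, then we may take case {\rm(i)}.
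\end{thm}

We first split off either a freely moving line, or a curve whose removal lowers the defect.

\begin{lem}\label{lem:step}
Let $Z$ be a family of defect $k$ and degree $d\ge8k+9$. Then $Z$ contains an irreducible variety of curves $C+R$, with $1\le a:=\deg R<d/2$, in which $C$ runs through a family of defect
$$k'\le k-(a-1)-G(R).$$
If $k'=k$, then $R$ is a line that can be chosen arbitrarily and independently of $C$.
\end{lem}

\begin{proof}
The members of $Z$ containing a given line form a locus of dimension at least $2d+g-2-k$. Those without simple components satisfy $E\le\frac32d+g-1$. Hence some non-integral member has a simple component. Let $d_1=d-a$ be the maximal degree of such a component, and let $Z'$ be a component of the non-integral locus on which it is attained. Write its general member as $C+R$, with $C$ simple of degree $d_1$. By Lemma~\ref{lem:purity},
\begin{equation}\label{eq:Zprime}
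\dim Z'\ge3d-2-k+G(C)+G(R).
\end{equation}
If $d_1=1$, then $E(C+R)\le2d$, contradicting \eqref{eq:Zprime}. So $d_1\ge2$.

\subsubsection*{Step 1: Forcing a line}
Suppose that $Z$ has a member $C+R$, where $C$ is simple of degree $d_1$, and $R$ contains a line $\ell$ transversal to $C$ and to a general member of $Z$. Form $\CZ$ with the $d$ points over $\ell$ marked. The restriction to $\ell$ of the equation of the image cycle is proportional to the product of the equations of the marked points. The ratio defines a Cartier divisor $\Lambda$, supported where the image contains $\ell$. Its degree is non-negative on every curve along which the marked points have constant images.

Let $\CR$ consist of the components of $\Lambda$ with a simple root of degree $d_1$ whose image is transversal to $\ell$. By the maximality of $d_1$, the degree of such a root does not change under generization within $\Lambda$. In particular, $\CR\ne\emptyset$. Let $(B,Y)$ be given by Lemma~\ref{lem:rigid}. Write $C+R$ now for its image cycle, and $g_1$ for the genus of $C$.

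We count the parameters on which the pointed root and the images of all the marked points depend once $C$ is fixed. If $\nu$ nodes on $Y$ lie over $\ell$, then their positions are fixed, and exactly $a+\nu$ marked points lie off $Y$. A contracted piece attached at one point carries at most one marked point, so Lemma~\ref{lem:pieces} applies. The number of parameters is therefore at most
\begin{equation}\label{eq:param}
a+u+g-g_1-G(R),
\end{equation}
where $u$ is the number of non-contracted pieces. A curve $\Phi$ through a general point of $B$ on which all these data are constant is admissible, provided that $R$ does not contain $C$ at any point of $\Phi$.

\subsubsection*{Step 2: The inequality $a<d/2$}
Write $R=\sum n_jR_j$ and $b_j:=\deg R_j$. We can prevent $R$ from acquiring the component $C$ as follows. Fix each $R_j$ with $b_j>d_1$, and require each $R_j$ with $b_j=d_1$ to pass through a fixed point off $C$. This imposes at most $c+G(R)$ conditions, where
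$$c:=\sum_{b_j>d_1}(3b_j-1)+\#\{j\mid b_j=d_1\}.$$
Since $d_1\ge2$, and $n_j\ge2$ whenever $b_j>d_1$, we have $c\le\frac32a$ and $c+\sum n_j\le\frac74a$.

Assume that $a\ge d/2$, so that $a>4k+4$. Fix a general $C$ and impose these conditions on $Z'$. By \eqref{eq:Zprime}, $R$ still moves in a complete variety of dimension at least $\frac32a-1-k\ge a+1$. So some such $R$ contains a general line, and Step 1 produces $(B,Y)$. Impose the same kind of conditions on $B$. Since $B$ has no admissible curve and $u\le\sum n_j$, we get from \eqref{eq:param}
$$3d+g-2-k=\dim B\le3d_1+g-1+\tfrac{11}{4}a.$$
Hence $a\le4k+4$, a contradiction.

\subsubsection*{Step 3: The conclusion}
Suppose first that, for a general fixed $C$, the curve $R$ moves in $Z'$ with at most $a+1$ parameters. Then \eqref{eq:Zprime} gives $k'\le k-2(a-1)-G(R)$. If $k'=k$, then $a=1$ and $R$ has two parameters.

Otherwise $a\ge2$, and some $R$ contains a general line. We apply Step 1. Since $a<d_1$, the curve $R$ never contains $C$. As $u\le a$, it follows from \eqref{eq:param} that the images of the root form a family of dimension at least $\dim B-2a-g+g_1+G(R)$. Its defect is at most $k+1-a-G(R)$.
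\end{proof}

\begin{lem}\label{lem:anchor}
Under the assumptions of Theorem~\ref{thm:large}, some limit of $Z$ has a large component satisfying {\rm(i)} or {\rm(ii)}.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:step} to $Z$, then to the resulting family, and so on, until $t:=16k+1$ applications have left the defect unchanged. An application that lowers the defect by $\kappa\ge1$ splits off a curve of degree at most $2\kappa$ with $E\le5\kappa$. So the degree never falls below $d-18k-1>d/2$, and the lemma remains applicable.

Each time a free line splits off, connectedness provides a node of the limit over a point where this line meets the remaining curve. Both this point and the line through it are arbitrary. This property is closed, so we may keep the point on the remaining curve in all later degenerations. We obtain a limit with image
$$\xi=C+R+\ell_1+\dots+\ell_t,\qquad\deg R\le2k,\quad E(R)\le5k,$$
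that has nodes over general points $e_1,\dots,e_t\in C$, where $\ell_i$ is a general line through $e_i$. The support of $R$ depends on at most $5k$ parameters, so it contains at most $5k$ of the $e_i$. Absorb the corresponding lines into $R$. Now $\deg R\le7k$, and at least $11k+1$ lines remain. For each of them, $e_i$ is an ordinary node of $\xi$.

Let $\tau_i$ be the local smoothing parameter of $e_i$ on $|\CO_{\PP^2}(d)|$. There is an \'etale local branch $B_0$ of $Z$ at $\xi$ on which no $\tau_i$ vanishes identically. Construct $B_0\supset B_1\supset\dots\supset B_s$, with $s=10k+1$, as follows. Choose a $\tau_i$ that is non-zero on $B_{j-1}$, and let $B_j$ be a component of its zero locus. Call the component of the generic curve of $B_j$ whose specialization contains $C$ the {\em main} one. Suppose that some $\tau_i$ vanishes on $B_j$, and that the specialization of the main component contains $\ell_i$. Then $e_i$ gives a self-node, and we are done. Assume that this never happens.

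By Lemma~\ref{lem:E}, at each step $E$ drops by at least the number of parameters $\tau_i$ that become zero. On the other hand, $E\ge\dim B_j=\dim Z-j$ on $B_j$. Hence at most $j+k$ parameters vanish on $B_j$, so the construction can be carried out. Moreover, $E$ drops by exactly one in all but at most $k$ steps.

In such a step, Lemma~\ref{lem:E} shows that the stable limit of the main component has the single node $e_i$. It thus consists of the new main component and of a curve that specializes to the union of $\ell_i$ with a part of $R$. This part is non-empty at most $7k$ times. So in at least $2k+1$ steps the curve that splits off is a line.

Take a limit along $B_0$ over the generic point of $B_s$. Lemma~\ref{lem:E} gives $v\le2s+2k$, and the chosen nodes account for $2s$ of these special points. Therefore one of the $2k+1$ lines has no further special point. It is a leaf attached to the main component. Finally, the lines $\ell_i$ miss $\Sigma$, and this persists under generization.
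\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Take a limit satisfying (i) or (ii), and let $\CR$ be the set of all rooted divisors satisfying the same condition, with a large root. Both conditions are preserved by any generization that keeps the distinguished node. So $\CR\ne\emptyset$, and requirement (3) of admissibility is automatic. Lemma~\ref{lem:rigid} gives $(B,Y)$ such that a general point of $B$ is determined, up to finitely many choices, by the pointed root and, in case (ii), by the direction of the leaf. Lemma~\ref{lem:pieces} with $u\le a$ yields
$$\dim Z_1\ge\dim Z-(g-g_1)-a\quad\text{in case (i)},\qquad\dim Z_1\ge\dim Z-(g-g_1)-a-2\quad\text{in case (ii)}.$$
These are the asserted bounds on $k_1$.

The special points of $Y$ lie over singular points of the image cycle. Hence $B\to|\CO_{\PP^2}(d)|$ is generically finite, and Lemma~\ref{lem:E} shows that $Y$ has at most $2k+2$ special points. Thus $\dim Z-1\le\dim Z_1+2k+3$, which gives $g-g_1\le3k+4$.

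If $k_1=k$ in case (ii), then $a=1$, and generic finiteness gives $\dim Z-1\le\dim Z_1+2$. This forces $g_1=g$ and equality, so the leaf is arbitrary.
\end{proof}

\section{Zariski's theorem in positive codimension}\label{sec:zariski}

\begin{proof}[Proof of Theorem~\ref{thm:zariski}]
Replace $Z$ by its closure, and argue by induction on $d+g$.

\subsubsection*{Step 1: A smaller family}
We construct a family $Z'$ whose general member is the image of a simple component of a limit of $Z$, and whose invariants satisfy
\begin{equation}\label{eq:smaller}
d'+g'<d+g,\quad k'\le k,\quad d'\ge42(k'+1),\quad d-d'\le k+3,\quad g-g'\le3k+4.
\end{equation}
Apply Theorem~\ref{thm:large} to $Z$. If we get case (ii) with $k_1=k$, apply it to $Z_1$, and so on, at most three times in total. If case (i) occurs, then attaching general leaves gives a limit of $Z$ itself that satisfies (i). We then take $Z'$ from case (i) for $Z$. If case (ii) occurs with a smaller defect $k'$, then the resulting family has $d-d'\le3+(k-k')/2$, and it satisfies \eqref{eq:smaller}.

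In the remaining case there is a map $f_3\colon X\to\PP^2$ of degree $d-3$ and genus $g$, birational onto its image, such that $f_3+B$ is a limit of members of $Z$ for every $B\in{\rm Sym}^3X$. We may assume that $r(Z)>0$. Consider the triples $(f,x,q)$, where $f$ normalizes a general member of $Z$, $df(x)=0$, and $q=f(x)$. Take a component dominating $Z$, and let $Z^\bullet$ be its closure among the tuples $(X,L,s,x,q)$ with $X$ smooth and $s\ne0$.

Each $f_3+B$ lifts to $Z^\bullet$. So there is a point $x\in X$ that occurs in such lifts for a surface of divisors $B$. The divisors $x+{\rm Sym}^{i-1}X\subset{\rm Sym}^iX$ are ample, and hence $B\ge2x$ for one of them.

On $Z^\bullet$, the restriction $s|_{2x}$ takes values in the line of $K^3$ defined by $q$. Its vanishing is therefore two conditions, and it defines a locus of dimension at least $\dim Z-2$ through the point just found. On this locus, divide $s$ by the equation of $2x$, and forget $x$ and $q$. We get a variety of dimension at least $\dim Z-5$ in degree $d-2$. Its general member has at most one base point, and removing it costs at most one more parameter. The resulting maps are birational, since they generize $f_3$. Their images form a family of genus $g$, degree at least $d-3$, and defect at most $k-1$. It satisfies \eqref{eq:smaller}.

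\subsubsection*{Step 2: Improving the bound}
By induction and Lemma~\ref{lem:r}, we have $r(Z)\le10k+14$. Suppose that $r(Z)>2k$. On a general member, choose a subdivisor $\sum_{\alpha=1}^br_\alpha x_\alpha\le\Ram$ of degree $2k+1$. Consider jets along $H=\sum(r_\alpha+1)x_\alpha$. Their length is $m\le4k+2$, so $3d>m+r(Z)$ and Lemma~\ref{lem:smooth} applies.

In any characteristic, at least $\lceil r_\alpha/2\rceil$ of the integers $1,\dots,r_\alpha$ are non-zero in $K$. So the vanishing of $df$ on $r_\alpha x_\alpha$ imposes at least $2\lceil r_\alpha/2\rceil$ conditions on the jet. The points $x_\alpha$ account for $b$ parameters. Hence
$$k\ge\sum\big(2\lceil r_\alpha/2\rceil-1\big)\ge\sum r_\alpha/2>k,$$
a contradiction.
\end{proof}

\begin{cor}\label{cor:dim}
If $\gamma$ has length $m$ and $d\ge42(2m+1)$, then $\CV_{g,d}(\gamma)$ is empty or has pure dimension $3d+g-1-m$. Lemma~\ref{lem:smooth} applies at a general point of each component.
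\end{cor}

\begin{proof}
The embedding $\iota$ depends on at most $m$ parameters. So the image of a component is dense in a family of defect at most $2m$, and therefore $r\le4m$.
\end{proof}

\section{Lowering the genus of maps with prescribed jets}\label{sec:jets}

Throughout this section, $\gamma$ is a jet of length $m\ge1$, and $V$ is an irreducible component of $\CV_{g,d}(\gamma)$. We denote by $\overline V$ its closure in $\CQ_{g,d}(\gamma)$. Our goal is the following result.

\begin{thm}\label{thm:drop}
If $d\ge130m$ and $g\ge1$, then $\overline V$ contains a divisor whose general point is a map without base points from an irreducible one-nodal curve, birational onto its image.
\end{thm}

\begin{lem}\label{lem:onenode}
If $d\ge127m$, then $\overline V$ contains a map without base points whose source has exactly one node. The source is either a large component with a self-node, or the union of a large component containing $H$ with a leaf.
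\end{lem}

We first deduce the theorem from the lemma.

\begin{proof}[Proof of Theorem~\ref{thm:drop}]
We claim that $\overline V$ contains a point $x+B$, where $\deg B\le m$, and $x$ is a map from an irreducible one-nodal curve that is birational onto its image.

In the first case of Lemma~\ref{lem:onenode} this is clear. In the second, the node persists on a divisor in $\overline V$. By Corollary~\ref{cor:dim}, this divisor consists of all the maps in some component $V_1\subseteq\CV_{g,d-1}(\gamma)$ with an arbitrary leaf attached. Hence $\overline V$ contains $x+b$ for all $x\in\overline V_1$ and all smooth points $b$. Apply the lemma to $V_1$, and continue. If the first case occurs within $m$ applications, the claim follows.

Otherwise $\overline V$ contains $x+H$ for some $x\in\CV_{g,d-m}(\gamma)$. The locus $\{s|_H=0\}$ is cut out in $\CQ_{g,d}(\gamma)$ by $m$ equations. Near $x+H$, it consists of the points $f+H$, where $f$ is {\em any} birational map of degree $d-m$ and genus $g$, and $\iota$ is arbitrary. By \cite{CHT23}, these points form an irreducible locus of dimension $3(d-m)+g-1+m=\dim V-m$. So $\overline V$ contains all of it. Letting $f$ degenerate to a partial normalization of a nodal curve of genus $g-1$ proves the claim.

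The node of $x+B$ persists on a divisor in $\overline V$. Its general point has $b\le m$ base points, and the residual map is birational because $d-m>d/2$. Suppose that the base divisor meets $H$ in length $b'$. Remove it and normalize the curve. We obtain a point of $\CV_{g-1,d-b}(\gamma')$, where $\gamma'$ is a truncation of $\gamma$ of length $m-b'$. Recovering $\iota$ and the base divisor takes at most $b$ parameters. By Corollary~\ref{cor:dim},
$$\dim V-1\le3(d-b)+g-2-(m-b')+b\le\dim V-1-b.$$
Hence $b=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:onenode}]
Apply Theorem~\ref{thm:large} to the image of $V$, with $k\le2m$ and $\Sigma=\gamma(H)$. We get a limit with a large component $Y$ and a distinguished node $e$. The component $Y$ has degree $d_1\ge d-m-1$ and genus at least $g-6m-4$. By Theorem~\ref{thm:zariski}, its ramification is $r_1\le4m$.

\subsubsection*{Step 1: The model}
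Realize this limit over a complete discrete valuation ring $A$ with uniformizer $\varpi$ and algebraically closed residue field. We can arrange that the generic fiber, with its embedding $\iota$, is a point of $V$ that lies on no other component. Contract all components of the special fiber except $Y$ and, in case (ii), the leaf \cite[\S6.7]{BLR}. We obtain a normal model $\CX$ whose special fiber $X_0$ is reduced, with total $\delta$-invariant $\delta\le6m+5$.

Choose general affine coordinates $x,y$ on the plane, and regard them as functions on $\CX$. Their polar divisor $D$ is horizontal. Let $\CI$ be the ideal of the closure of $H$. It is trivial at $e$ and along the leaf.

Set $U_0:=X_0\setminus\{e\}$, which is affine. Let $U_1$ be an affine neighborhood of $e$ that misses $D$ and the closure of $H$, and such that $x$ is \'etale on $U_{01}:=U_1\setminus\{e\}$. Denote the corresponding $\varpi$-adic formal schemes by $\fU_0,\fU_1,\fU_{01}$.

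\subsubsection*{Step 2: The linear problem}
We claim that the map
\begin{gather*}
\Theta\colon\CO(\fU_{01})\oplus\CI(\fU_0)^2\oplus\CO(\fU_1)^2\longrightarrow\CO(\fU_{01})^2,\\
(\theta,\zeta_0,\zeta_1)\longmapsto\theta\cdot(1,dy/dx)+\zeta_1-\zeta_0,
\end{gather*}
is surjective. It is enough to check this modulo $\varpi$.

The reduction of $\CI$ generates an ideal of colength at most $m+\delta$ on the normalization of $X_0$, and the conductor has degree at most $2\delta$. Their product $\CO(-W)$ is contained in the reduction of $\CI$. Here $\deg W|_Y\le m+3\delta$, and $W$ is a single point on the leaf.

By Serre duality, a functional on the cokernel is a pair of differentials $\omega_1,\omega_2$ on the normalization, with poles bounded by $W$, such that $\omega_1\,dx+\omega_2\,dy=0$. So $(\omega_1,\omega_2)=\varphi\,(dy,-dx)$ for a section $\varphi$ of $f^*\CO(-2)(W+\Ram)$. This bundle has degree $-1$ on the leaf, and degree at most $m+3\delta+r_1-2d_1<0$ on $Y$. The claim follows.

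\subsubsection*{Step 3: The deformation}
Near $e$, the model is given by $uv=t_0$, where $t_0\in\varpi A$. Deform the affine formal scheme $\fU_1$ over $A[[t]]$ so that this equation becomes $uv=t_0+t$, and extend $x$ and $y$ arbitrarily. Trivialize this deformation over $U_{01}$ by means of $x$. For $\theta\in t\,\CO(\fU_{01})[[t]]$, let $\sigma_\theta$ be the automorphism of $\CO(\fU_{01})[[t]]$ that is the identity modulo $t$ and sends $x$ to $x+\theta$. Consider the equation
$$\sigma_\theta\big((x,y)+\zeta_1\big)=(x,y)+\zeta_0,$$
where $\zeta_0\in t\,\CI(\fU_0)^2[[t]]$, and $\zeta_1$ is a pair of functions divisible by $t$ on the deformation of $\fU_1$. Its linear part is $\Theta$, so it can be solved order by order in $t$.

Glue the deformation of $\fU_1$ to the trivial deformation of $\fU_0$ by $\sigma_\theta$. By Grothendieck's existence theorem, we get a projective curve over $A[[t]]$ with a pair of rational functions. Since $\fU_0$ is not deformed and $\zeta_0$ lies in $\CI$, the divisor $D$, the polar parts along it, the embedding of $H$, and the jet along $H$ are all unchanged. We obtain a morphism to $\CQ_{g,d}(\gamma)$ from an open subset of $\Spec A[[t]][1/\varpi]$ that contains the points $t=0$ and $t=-t_0$. This subset is irreducible, so its image lies in $\overline V$.

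The curve over $t=-t_0$ has exactly one node, and this node specializes to $e$. Its component that specializes onto $Y$ is large and contains $H$. In case (ii), the other component is a leaf. So this point has the required properties.
\end{proof}

\section{The proof of the Main Theorem}\label{sec:main}

Call a jet {\em sufficient} if all its extensions to formal arcs parameterize reduced curve germs, with the same $\delta$-invariant at each point of $\gamma(H)$. Both the Main Theorem and Theorem~\ref{thm:blowup} will follow from the next statement.

\begin{thm}\label{thm:jets}
Let $\gamma$ be a sufficient jet of length $m\ge1$ and total $\delta$-invariant $\delta(\gamma)$, and let $d\ge130m$. Then $\CV_{g,d}(\gamma)$ is non-empty and irreducible for $0\le g\le\binom{d-1}2-\delta(\gamma)$. The image of a general map has only nodes outside $\gamma(H)$. It has only the prescribed branches at $\gamma(H)$, and it misses any given finite set disjoint from $\gamma(H)$.
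\end{thm}

Call a map with these properties {\em good}. We will use the following consequence of sufficiency. When maps with jet $\gamma$ specialize to one that has only the prescribed branches at $\gamma(H)$, no other singular point can specialize to $\gamma(H)$. Indeed, the sources are smooth there, so the local $\delta$-invariant is conserved, and the prescribed branches account for all of it.

\begin{lem}\label{lem:rational}
Theorem~\ref{thm:jets} holds for $g=0$. The monodromy acts as the full symmetric group on the nodes outside $\gamma(H)$ of a good rational curve.
\end{lem}

\begin{proof}
The pairs $(\iota,s)$ on $\PP^1$ form a vector bundle $\mathcal P$ over the irreducible variety of embeddings $\iota$. The sections vanishing on $H$ surject onto $\CO(d)^3|_\Delta$ for every divisor $\Delta$ of degree at most $8$ disjoint from $H$. Hence base points, ramification points, tangencies, triple points, and extra branches through given points all occur in their expected codimension outside $H$. So a general map is good. For the same reason, the variety of maps with two ordered nodes is irreducible, and the monodromy is doubly transitive.

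Suppose that there are at least two nodes. The same surjectivity gives a map that is good except for one pair of smooth branches with contact of order two. The scheme of triples $(f,x,x')$ with $x\ne x'$ outside $H$ and $f(x)=f(x')$ is smooth. At this pair of branches, its fiber over $\mathcal P$ has length two. So it defines an integral, generically \'etale double cover of the strict henselization of $\mathcal P$. The other nodes are \'etale there, and the local monodromy is a transposition. A doubly transitive group containing a transposition is the full symmetric group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jets}]
Let $N_g\subset\CQ_{g,d}(\gamma)$ consist of the maps obtained from good rational maps by gluing the preimages of $g$ nodes outside $\gamma(H)$. By Lemma~\ref{lem:rational}, $N_g$ is non-empty and irreducible. A rational curve has $r\le2d-2$, so Lemma~\ref{lem:smooth} applies along $N_g$. Hence exactly one component of $\CV_{g,d}(\gamma)$ has a closure that meets $N_g$. This closure contains $N_g$, and the general member of this component is good.

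It remains to show that $\overline V$ meets $N_g$ for every component $V$. We argue by induction on $g$. Normalization maps the divisor of Theorem~\ref{thm:drop} to $\CV_{g-1,d}(\gamma)$ with finite general fibers. By Corollary~\ref{cor:dim} and the induction hypothesis, this map is dominant. Specialize the normalized map to a point of $N_{g-1}$. The preimages of the node have a common image, which is a singular point outside $\gamma(H)$. It specializes to a node of the rational curve outside $\gamma(H)$, distinct from the $g-1$ nodes already glued. Gluing the two preimages throughout the specialization gives a point of $\overline V\cap N_g$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By \cite{CHT23}, we may assume that $M:=M(\bD)\ge1$. The sequences of blow-ups $S\to\PP^2$ with the proximity relations of $\bD$ form a smooth irreducible variety. Indeed, each center is either determined by the previous ones, or varies in an open subset of the plane or of an exceptional curve. Write $K_{S/\PP^2}=\sum a_FF$. The type prescribes the intersection number $\rho_F$ of the strict transform with each exceptional curve $F$, and $M=\sum a_F\rho_F$.

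Let $J$ parameterize such a sequence together with $\rho_F$ jets of length $a_F+1$ on $S$ for each $F$. We require these jets to be transversal to $F$, at distinct smooth points of the exceptional divisor. Then $J$ is smooth and irreducible. Each of its points defines a plane jet $\gamma$ of length $m\le2M$.

If two arcs agree modulo $z^n$ and have multiplicity $\mu<n$ at the center of a blow-up, then their lifts agree modulo $z^{n-\mu}$. For an arc transversal to $F$, these multiplicities add up to $a_F$. Hence all the extensions of $\gamma$ have the same multiplicities at all the centers, and they meet the exceptional divisor transversally at the same points. In particular, $\gamma$ is sufficient.

It follows that $V_{g,d}(\bD)$ is the image of the union over $J$ of the good loci in $\CV_{g,d}(\gamma)$. These loci are irreducible by Theorem~\ref{thm:jets}. By Corollary~\ref{cor:dim}, their union is smooth over $J$ on an open set that is dense in every fiber. Therefore it is irreducible.
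\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Set $\rho_F:=\CL.F$, so that $M=\sum a_F\rho_F$. If $M=0$, the assertion follows from \cite{CHT23}. Otherwise, run the previous proof with $S$ fixed. It shows that the curves in $V^\irr_{g,\CL}$ meeting the exceptional divisor transversally at smooth points form a non-empty irreducible locus, whose general member is nodal. We must show that this locus is dense and has the asserted dimension.

Every component of the space of birational maps of genus $g$ to $S$ in the class $\CL$ has dimension at least $3d-M+g-1$. By Theorem~\ref{thm:zariski}, its general member has $r\le2M$. So the normal sheaf of this member, modulo torsion, has degree at least $2g-2+3d-3M>2g$. Its first cohomology therefore vanishes, also after twisting down by any effective divisor of degree two. Thus the component has the expected dimension, and on a dense open subset the evaluations on all subschemes of length two are smooth. By a dimension count, a general member is transversal to the exceptional divisor, avoids its singular points, and meets it at distinct points.
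\end{proof}

\section{Sharpness}\label{sec:examples}

We show that the linear order of the hypothesis cannot be improved in Theorem~\ref{thm:zariski} or in the Main Theorem. The first example is in the spirit of \cite{Tyo13}.

\begin{ex}\label{ex:strange}
Let ${\rm char}\,K=p>0$ and $d=pn$. Take the smooth curves of degree $d$ in $\PP(1,1,p)$ that miss the vertex, and map them to the plane by $(u_0:u_1:w)\mapsto(u_0^p:u_1^p:w)$. Their images have degree $d$ and genus $g=(n-1)(d-2)/2$, and they depend on $d+2n+g-1$ parameters. So the defect is less than $2d$. On the other hand, one affine coordinate is a $p$-th power, and hence $r\ge2g-2$. This grows quadratically with $d$.
\end{ex}

\begin{prop}\label{prop:sharp}
Let $K=\mathbb C$ and $b\ge2$. The variety of integral curves of degree $d=10b-4$ and genus $9b-9$, with $3d-12$ cusps and otherwise only nodes, is reducible.
\end{prop}

\begin{proof}
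Let $B$ be the branch curve of a general projection to the plane of $\PP^1\times\PP^1$, embedded by $\CO(2,b)$. By \cite{CF11}, it is irreducible and has only nodes and cusps, and there are two simple ramification points over each node. The ramification curve is smooth of bidegree $(4,3b-2)$, which gives the degree and the genus of $B$. The class of $B$ is the class $8b-4$ of the surface, so $B$ has $3d-12$ cusps by Pl\"ucker's formula. At each node of $B$, the two local meridians act on the sheets by different transpositions.

We construct another curve with the same invariants, using two known facts. First, if a curve of degree $d$ has only nodes and fewer than $3d$ cusps, then its singularities deform independently \cite[Chapter~VIII]{Zar71}. Second, an integral curve of degree $d$, genus $g$ and class $c\ge2g-d+2$ deforms to a curve with the same invariants that has only nodes and cusps \cite{Shu98}.

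Consider the pairs $(d,c)$ realized by integral curves with $d+c=2g+9$. By duality, this set is symmetric. A curve of this kind with only nodes and cusps has $3d-11$ cusps and $\frac12\big((d-5)^2+8-c\big)$ nodes. Smoothing a node takes $(d,c)$ to $(d,c+2)$. Start from a rational quartic with one cusp and two nodes, which realizes $(4,5)$. Alternating the dual move with this one, we reach $(8b-4,8b-5)$. Further dual moves lead to $(10b-4,8b-5)$.

Finally, deform one cusp into a node. The resulting curve has the same degree, genus and number of cusps as $B$. The two meridians at the new node are equal in the fundamental group of the complement. Hence this curve is not an equisingular deformation of $B$.
\end{proof}

Zariski's sextics also have $3d-12$ cusps. We do not know whether, over $\mathbb C$, every non-empty variety of integral curves of degree $d$ and given genus, with nodes and a given number $\kappa<3d-12$ of cusps, is irreducible.

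\end{document}
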